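# Coherence of iterated extensions of free groups, special groups, and 3-manifold group rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be obtained from a free group by finitely many extensions with cyclic or finite quotient. We prove that $G$ is coherent, and that $kG$ is left coherent for every left Noetherian ring $k$. This is the converse, predicted by Fisher, Linton and Sánchez-Peralta, of their structure theorem for coherent special groups. It completes the characterisation of coherent virtually special groups in all dimensions. We also deduce that every 3-manifold group has a coherent group ring over every Noetherian ring, and that torsion-free 3-manifold groups are regular coherent in the sense of Waldhausen.

## 1. Introduction

A group is *coherent* if its finitely generated subgroups are finitely presented. A ring is *coherent* if its finitely generated left ideals are finitely presented; equivalently, all finitely presented left modules are of type $\mathrm{FP}_\infty$. Modules are left modules, and Noetherian means left Noetherian.

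A Noetherian ring is *regular* if each finitely generated module has finite projective dimension. Following Waldhausen [Wa], a group $G$ is *regular coherent* if, for every regular Noetherian ring $k$, each finitely presented $kG$-module has a finite resolution by finitely generated projective modules.

Write $H\preceq G$ if there is a finite chain
$$H=G_0\trianglelefteq G_1\trianglelefteq\dots\trianglelefteq G_r=G$$
in which each $G_{i+1}/G_i$ is infinite cyclic or finite. Let $\mathcal P$ be the class of groups $G$ having a free subgroup $F\preceq G$. The subgroup $F$ need not be normal or finitely generated.

### Previous results

- Scott [Sc] proved that 3-manifold groups are coherent. Feighn and Handel [FH] proved coherence of mapping tori of injective endomorphisms of free groups. Kropholler, Vidussi and Walsh [KVW] showed that the group of an aspherical surface bundle over a surface is coherent exactly when its Euler characteristic vanishes.
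- Waldhausen [Wa] and Åberg [Åb] showed that coherence of group rings is preserved by amalgams and HNN extensions over virtually polycyclic subgroups.
- Jaikin-Zapirain and Linton [JL] proved coherence of one-relator groups, of their group algebras in characteristic zero, and of the group algebras of free-by-cyclic groups over fields. Their method uses global dimension two. It also covers free-by-(poly-$\mathbb Z$) groups of dimension two; see [FS].
- Kielak and Linton [KL, Corollary 1.2] proved that $KG$ is coherent when $K$ is a field and $G$ is a 3-manifold group with $\operatorname{cd}_{\mathbb Q}G<3$. This excludes closed aspherical manifolds, and it excludes integer coefficients.
- Fisher, Linton and Sánchez-Peralta [FLS] characterised coherence for virtually RFRS groups of dimension two. In arbitrary dimension they proved that every finitely generated coherent virtually special group lies in $\mathcal P$ [FLS, Corollary 1.4], and they predicted the converse.

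### New results

**Theorem A.** *Let $G\in\mathcal P$.*

1. *The ring $kG$ is coherent for every Noetherian ring $k$, commutative or not.*
2. *The group $G$ is coherent, and its finitely generated subgroups are of type $\mathrm F_\infty$.*
3. *If $G$ is torsion-free, then it is regular coherent.*

**Theorem B.** *For a finitely generated virtually special group $G$, the following are equivalent.*

1. *$G$ is coherent.*
2. *$G\in\mathcal P$.*
3. *$kG$ is coherent for every Noetherian ring $k$.*
4. *$kG$ is coherent for some nonzero commutative ring $k$.*

The implication (1)⇒(2) is the result of [FLS] quoted above. Theorem B shows that coherence of a group and of its group ring are equivalent for these groups, with no restriction on dimension.

**Theorem C.** *Let $G$ be the fundamental group of a connected 3-manifold. Then $kG$ is coherent for every Noetherian ring $k$. In particular $\mathbb ZG$ is coherent. If $G$ is torsion-free, then it is regular coherent.*

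As far as I know, this was open for closed hyperbolic 3-manifolds even over a field.

### Method

He, Van Oystaeyen and Zhang [HVZ] study 3-Calabi–Yau algebras that are Ore extensions of 2-Calabi–Yau algebras. Following Smith and Piontkovski, they prove graded coherence for a family of these by separating a free part from a Noetherian part. The group ring of a fibred 3-manifold has the same shape. It is a skew Laurent extension of a surface group ring, which is in turn a skew Laurent extension of a free group ring.

As [HVZ] points out, coherence does not pass to Ore extensions. We find a stronger property that does pass to the extensions at hand. Call a $kF$-module $M$ *admissible* if $\operatorname{Tor}_1^{kF}(k((F)),M)=0$, where $k((F))$ is a Malcev–Neumann ring. We prove a Hilbert basis theorem for admissible modules (Theorem 5.1).

Several ingredients have precedents. Tor with a large overring is used in [JL]. Our closure operation is modelled on Cohn's theory of modules over free ideal rings [Co] and on Jaikin-Zapirain's $L^2$-closed subgroups. The minimisation in §5 is a module version of Stallings folding, in the spirit of [FH]. Ordinal length, which replaces dimension over a field, is due to Gulliksen [Gu].

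In §§2–5, $k$ is a fixed Noetherian ring.

## 2. Series with Noetherian coefficients

For a submodule $N$ of a Noetherian module $M$, define an ordinal by Noetherian recursion:
$$\rho(N)=\sup\{\rho(N')+1: N\subsetneq N'\subseteq M\}.$$
The *length* of $M$ is $\ell(M)=\rho(0)$. It has two properties.

- **(L1)** If $N\neq0$, then $\ell(M/N)=\rho(N)<\ell(M)$.
- **(L2)** Let $M'$ be a Noetherian module, possibly over another ring. If there is a strictly increasing map $f$ from the submodules of $M$ to those of $M'$, then $\ell(M)\le\ell(M')$. Indeed, $\rho(N)\le\rho(f(N))$ by Noetherian induction.

Let $F$ be a free group, and choose a bi-invariant total order on it. For a $k$-module $V$, let $V((F))$ be the set of functions $F\to V$ with well-ordered support.

We use Neumann's lemmas [Ne]. The product of two well-ordered subsets is well-ordered, and each of its elements has only finitely many factorisations. A well-ordered subset of $\{g\ge1\}$ generates a well-ordered monoid. Thus the convolution
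$$(a\xi)(g)=\sum_{xy=g}a(x)\xi(y)$$
makes $E=k((F))$ a ring containing $kF$, and makes $V((F))$ an $E$-module.

Noetherianity of such series rings goes back to Ribenboim [Ri]. We need the following form.

**Lemma 2.1.** *The ring $E$ is faithfully flat as a right $k$-module. If $V$ is a finitely generated $k$-module, then $E\otimes_kV=V((F))$, this $E$-module is Noetherian, and*
$$\ell_E(V((F)))=\ell_k(V).$$

*Proof.* The functor $V\mapsto V((F))$ is exact. The natural map $E\otimes_kV\to V((F))$ is bijective for $V=k^n$, hence for every finitely presented $V$. Since $k$ is Noetherian, $E\otimes_k-$ is therefore exact on finitely generated modules and kills no nonzero one. This gives faithful flatness.

For an $E$-submodule $N\subseteq V((F))$, put
$$\operatorname{lc}(N)=\{\xi(1):\xi\in N,\ \xi(h)=0\text{ for all }h<1\}.$$
This is a $k$-submodule of $V$. If $\xi\in N$ vanishes below $g$, then $\xi(g)\in\operatorname{lc}(N)$, as one sees by multiplying by $g^{-1}$.

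Suppose that $N\subseteq N'$ and $\operatorname{lc}(N)=\operatorname{lc}(N')$. We show that $N=N'$. Choose $\xi_1,\dots,\xi_m\in N$, vanishing below $1$, such that the $\xi_i(1)$ generate $\operatorname{lc}(N)$. Let $Q$ be the monoid generated by their supports. Given $\eta\in N'$, the set $\Omega=\operatorname{supp}(\eta)Q$ is well-ordered.

We define functions $a_i:\Omega\to k$ recursively, so that $\eta-\sum a_i\xi_i$ vanishes at each $g\in\Omega$. Its value at $g$ involves only the $a_i(h)$ with $h\le g$. Suppose that the restrictions $a_i^{<g}$ have been defined. Then
$$\eta'=\eta-\sum_i a_i^{<g}\xi_i\in N'$$
is supported in $\Omega$ and vanishes below $g$. Hence $\eta'(g)=\sum\lambda_i\xi_i(1)$ for some $\lambda_i\in k$, and we set $a_i(g)=\lambda_i$. At the end, $\eta=\sum a_i\xi_i\in N$.

So $\operatorname{lc}$ is strictly increasing, and $V((F))$ is Noetherian. The map $U\mapsto U((F))$ is strictly increasing in the other direction. The lengths agree by (L2). ∎

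## 3. Admissible modules over a free group

Let $S$ be a basis of $F$, of any cardinality, and put $A=kF$. Unadorned tensor products are over $k$. For every $A$-module $M$ there is an exact sequence
$$0\to\bigoplus_{s\in S}A\otimes M\xrightarrow{\ d\ }A\otimes M\to M\to0,\qquad d\big((a\otimes m)_s\big)=as\otimes m-a\otimes sm. \tag{1}$$
It is isomorphic to the augmented chain complex, with coefficients in $M$, of the Cayley tree of $F$. In this tree the edge $(g,s)$ joins $g$ to $gs$.

Put $T_i(M)=\operatorname{Tor}_i^A(E,M)$, a left $E$-module. Since $A$ and $E$ are right $k$-flat, $T_i(A\otimes V)=0$ for all $i>0$ and all $k$-modules $V$. So (1) computes $T_*(M)$. In particular $T_2=0$, and $T_1$ is left exact.

**Definition.** The module $M$ is *admissible* if $T_1(M)=0$.

A *patch* $\mathbf V$ in $M$ consists of a finitely generated $k$-submodule $V\subseteq M$ and $k$-submodules
$$V_s\subseteq V\cap s^{-1}V\qquad(s\in S),$$
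all but finitely many of them zero. Restricting $d$ gives an exact sequence
$$0\to\bigoplus_sA\otimes V_s\to A\otimes V\to P(\mathbf V)\to0. \tag{2}$$
This defines a finitely presented module $P(\mathbf V)$, with a natural map to $M$ whose image is $AV$.

By Lemma 2.1, $T_1(P(\mathbf V))$ and $T_0(P(\mathbf V))$ are the kernel and cokernel of the $E$-linear map
$$\partial_{\mathbf V}:\bigoplus_sV_s((F))\to V((F)),\qquad(\partial_{\mathbf V}\xi)(g)=\sum_s\big(\xi_s(gs^{-1})-s\cdot\xi_s(g)\big).$$
Thus the edge $(g,s)$ contributes $\xi_s(g)$ at the vertex $gs$, and $-s\cdot\xi_s(g)$ at the vertex $g$. By flatness of $E$ over $k$,
$$T_1(M)=\bigcup_{\mathbf V}\ker\partial_{\mathbf V}, \tag{3}$$
a directed union over all patches in $M$. In particular, if $M$ is admissible, so is each $P(\mathbf V)$.

**Lemma 3.1.** *Suppose that $M$ is not admissible. Then there is a patch $\mathbf W$ in $M$ such that:*

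1. *$\partial_{\mathbf W}$ is surjective but not injective;*
2. *the finitely generated submodule $X=AW$ satisfies $T_0(X)=0$ and $T_1(X)\ne0$;*
3. *every homomorphism from $X$ to an admissible module is zero.*

*Proof.* Choose a patch $\mathbf V$ and $0\neq\xi\in\ker\partial_{\mathbf V}$. Let $W_s$ be the $k$-span of the values of $\xi_s$, and put $W=\sum_s(W_s+sW_s)$. This is a patch, and $\xi\in\ker\partial_{\mathbf W}$.

Fix an edge $(h,s)$ and put $w=\xi_s(h)$. Delete this edge from the Cayley tree, and let $\xi'$ be the restriction of $\xi$ to the edges of the component containing $hs$. Its supports are still well-ordered. Since $\partial_{\mathbf W}\xi=0$, the series $\partial_{\mathbf W}\xi'$ takes the value $-w$ at $hs$ and vanishes elsewhere.

The image of $\partial_{\mathbf W}$ is an $E$-submodule, so it contains $1\otimes w$. It then also contains
$$1\otimes sw=s\otimes w-\partial_{\mathbf W}\big((1\otimes w)_s\big).$$
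As the edge varies, the elements $w$ and $sw$ span $W$. This proves the first assertion.

Since $X$ is a quotient of $P(\mathbf W)$, we have $T_0(X)=0$. Since $\mathbf W$ is a patch in $X$, equation (3) gives $T_1(X)\neq0$.

Finally, let $f:X\to Y$ with $Y$ admissible. Then $f\circ\xi$ lies in $\ker\partial_{f(\mathbf W)}$, which is zero by equation (3). So $f$ kills every $W_s$, and these generate $X$. ∎

**Corollary 3.2.** *Free modules are admissible. Admissibility is preserved by submodules, extensions, filtered colimits and products. It does not depend on the order chosen on $F$.*

*Proof.* Only products and the change of order need an argument. If a product of admissible modules were not admissible, it would contain a nonzero $X$ as in Lemma 3.1. Every coordinate projection would vanish on $X$, which is absurd.

Suppose that $M$ is not admissible for one order, and take $\mathbf W$ as in Lemma 3.1. By (L1) and Lemma 2.1,
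$$\ell_k(W)<\ell_k\Big(\bigoplus_sW_s\Big).$$
This inequality does not involve the order. By (L2) and Lemma 2.1, the map $\partial_{\mathbf W}$ cannot be injective for any other order. ∎

The definition of $T_1$ does not involve $S$. Admissibility therefore depends only on the group $F$ and its action on the $k$-module $M$.

## 4. Changing the free subgroup

**Proposition 4.1.** *Let $F$ be free and $F'\preceq F$. A $kF$-module is admissible if and only if its restriction to $kF'$ is admissible.*

*Proof.* We may assume that $F'$ is normal in $F$, with finite or infinite cyclic quotient. Give $F'$ the order induced from $F$, and put $E'=k((F'))$. The bimodule
$$\Lambda=E'\otimes_{kF'}kF$$
is identified with the set of series in $E$ supported on finitely many cosets of $F'$. Call such series *bounded*. Since $kF$ is free over $kF'$,
$$\operatorname{Tor}_1^{kF'}(E',M)=\operatorname{Tor}_1^{kF}(\Lambda,M).$$
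If the index is finite, then $\Lambda=E$ and we are done.

Otherwise let $\varphi:F\to\mathbb Z$ be onto with kernel $F'$, and choose $t$ with $\varphi(t)=1$. Call $\varphi(g)$ the degree of $g$. By Corollary 3.2 we may choose the order on $F$. Compare degrees first, and break ties using any bi-invariant order. Then every series has degrees bounded below.

The module $\Lambda$ is right $k$-flat. As in equation (3), $\operatorname{Tor}_1^{kF}(\Lambda,M)$ is the union of the kernels of the maps $\partial_{\mathbf V}$ restricted to bounded series. So it suffices to show that $\partial_{\mathbf V}$ is injective whenever it is injective on bounded series.

Assume the latter, and let $\partial_{\mathbf V}\xi=0$. Choose $c\ge0$ with $|\varphi(s)|\le c$ whenever $V_s\ne0$. For $n\ge0$, split $\xi=\xi^{<n}+\xi^{\ge n}$ by degree. The series
$$\partial_{\mathbf V}\xi^{<n}=-\partial_{\mathbf V}\xi^{\ge n}$$
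is supported in degrees $[n-c,n+c]$. Thus $\zeta_n=t^{-n}\xi^{<n}$ is bounded, and $\partial_{\mathbf V}\zeta_n$ is supported in degrees $[-c,c]$.

The series in $V((F))$ supported in these degrees form an $E'$-module isomorphic to $V((F'))^{2c+1}$, which is Noetherian. The $E'$-span of all the $\zeta_n$ embeds in it under $\partial_{\mathbf V}$, and so is finitely generated. Hence the degrees occurring in the $\zeta_n$ are bounded independently of $n$. If $\xi$ were nonzero, the least degree of $\zeta_n$ would tend to $-\infty$. So $\xi=0$. ∎

The relation $\preceq$ is transitive. If $H\preceq G$ and $K\le G$, then $H\cap K\preceq K$, by intersecting the chain with $K$. In particular $\mathcal P$ is closed under subgroups.

Let $G\in\mathcal P$. Call a $kG$-module *admissible* if it is admissible over a free subgroup $F\preceq G$. If $F_1,F_2\preceq G$ are free, then $F_1\cap F_2\preceq F_i$ for $i=1,2$. By Proposition 4.1, the choice of $F$ is irrelevant. It follows that:

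- admissible $kG$-modules have the permanence properties in Corollary 3.2;
- admissibility is invariant under twisting by automorphisms of $G$;
- if $H\preceq G$, a $kG$-module is admissible if and only if it is admissible over $kH$.

Call a submodule $N\subseteq M$ *closed* if $M/N$ is admissible. Intersections of closed submodules are closed, because admissibility passes to products and submodules. So every submodule $N$ lies in a smallest closed submodule $\operatorname{cl}_G(N)$. Call $N$ *dense* if $\operatorname{cl}_G(N)=M$, and call a homomorphism *dense* if its image is dense.

**Lemma 4.2.**

1. *A submodule $N\subseteq M$ is dense if and only if every map from $M$ to an admissible module that kills $N$ is zero. In particular, composites of dense maps are dense.*
2. *Every submodule $N$ is dense in $\operatorname{cl}_G(N)$.*
3. *A directed union of closed submodules is closed.*
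4. *Let $H\trianglelefteq G$ have cyclic or finite quotient, and let $N$ be a $kH$-submodule of a $kG$-module $M$. Then $g\operatorname{cl}_H(N)=\operatorname{cl}_H(gN)$ for all $g\in G$. If $N$ is a $kG$-submodule, then $\operatorname{cl}_H(N)=\operatorname{cl}_G(N)$.*

*Proof.* The first three assertions hold because admissibility passes to submodules, extensions and filtered colimits, respectively.

For the last, multiplication by $g$ is semilinear with respect to an automorphism of $H$. It therefore permutes the closed $kH$-submodules of $M$, which gives the first formula. If $N$ is $G$-invariant, then so is $\operatorname{cl}_H(N)$. A $kG$-submodule is closed over $kG$ exactly when it is closed over $kH$, so the two closures agree. ∎

## 5. The basis theorem

**Theorem 5.1.** *Let $G\in\mathcal P$, and let $M$ be an admissible $kG$-module with a dense finitely generated submodule. Then $M$ is finitely presented. If $k$ is regular, then also $\operatorname{pd}_kM<\infty$.*

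We argue by induction along a chain from a free subgroup to $G$.

### 5.1. Free groups

Let $G=F$ be free. For a finitely generated $A$-module $N$, the $E$-module $T_0(N)$ is Noetherian and so has a length.

*Step 1: $M$ is finitely generated.* Choose a dense finitely generated submodule $N$ with $\ell(T_0(N))$ minimal. Suppose that $N\neq M$. Then $M/N$ is not admissible. By Lemma 3.1 it has a finitely generated submodule $X=N'/N$ with $T_0(X)=0$ and $T_1(X)\ne0$. Since $N'\subseteq M$ is admissible, the sequence
$$0\to T_1(X)\to T_0(N)\to T_0(N')\to0$$
is exact. The submodule $N'$ is dense and finitely generated, so (L1) contradicts minimality.

*Step 2: minimal patches are full.* Consider the patches $\mathbf V$ with $AV=M$; they exist by Step 1. Call one *minimal* if $\ell(T_0(P(\mathbf V)))$ is least possible. We claim that a minimal patch is *full*, meaning that
$$V_s=V\cap s^{-1}V\quad\text{for all }s\in S.$$
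Otherwise, enlarge one $V_s$ to $V'_s=V\cap s^{-1}V$, obtaining a patch $\mathbf V'$. By (2) there is an exact sequence
$$0\to A\otimes(V'_s/V_s)\to P(\mathbf V)\to P(\mathbf V')\to0.$$
As $P(\mathbf V')$ is admissible, we obtain an exact sequence
$$0\to E\otimes(V'_s/V_s)\to T_0(P(\mathbf V))\to T_0(P(\mathbf V'))\to0.$$
The first term is nonzero by faithful flatness. This contradicts minimality.

*Step 3: expanding a minimal patch.* Let $\mathbf V$ be minimal and let $s\in S$. Define a larger patch $\mathbf V'$ by one of the rules
$$\text{(a)}\quad V'=V+sV,\ \ V'_s=V;\qquad\qquad\text{(b)}\quad V'=V+s^{-1}V,\ \ V'_s=s^{-1}V,$$
leaving $V_u$ unchanged for $u\neq s$. The quotient of the two-term complex of $\mathbf V'$ by that of $\mathbf V$ is
$$A\otimes(V'_s/V_s)\to A\otimes(V'/V).$$
In case (a) this map is $a\otimes v\mapsto-a\otimes sv$. In case (b) it is $a\otimes v\mapsto as\otimes v$. Both are bijective, because $V_s=V\cap s^{-1}V$. So $P(\mathbf V)\to P(\mathbf V')$ is an isomorphism. In particular $\mathbf V'$ is again minimal, and hence full.

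*Step 4: conclusion.* Let $\mathbf V$ be minimal, and let $x$ lie in the kernel of the surjection $P(\mathbf V)\to M$. By exactness of (1), $x$ maps to zero in $P(\mathbf U)$ for some patch $\mathbf U\supseteq\mathbf V$.

Since $M=\sum_{g\in F}gV$, finitely many expansions turn $\mathbf V$ into a patch $\mathbf V''$ with $V''\supseteq U$. As $\mathbf V''$ is full, also $V''_s\supseteq U_s$ for all $s$. The isomorphism $P(\mathbf V)\to P(\mathbf V'')$ therefore factors through $P(\mathbf U)$, and $x=0$.

So $M\cong P(\mathbf V)$ is finitely presented. As $k$-modules, the first two terms of (2) are direct sums of copies of finitely many finitely generated modules. If $k$ is regular, it follows that $\operatorname{pd}_kM<\infty$.

### 5.2. A chain condition

**Lemma 5.2.** *Suppose that Theorem 5.1 holds for $H$. Let $L_1\to L_2\to\cdots$ be dense maps of admissible $kH$-modules, where $L_1$ has a dense finitely generated submodule. Then all but finitely many of these maps are isomorphisms.*

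*Proof.* The colimit $L$ is admissible, and $L_1\to L$ is dense by Lemma 4.2(1). So $L$ and all the $L_i$ have dense finitely generated submodules, and are finitely presented.

The identity of $L$ therefore factors through some $L_i$. The kernel of the split surjection $L_i\to L$ is finitely generated, so it maps to zero in $L_j$ for all large $j$. For such $j$,
$$L_j=\operatorname{im}(L_i\to L_j)\oplus\ker(L_j\to L).$$
The first summand is dense and the second is admissible. Hence the second is zero, and $L_j\to L$ is an isomorphism. ∎

### 5.3. The inductive step

Let $H\trianglelefteq G$ have finite or infinite cyclic quotient, and assume the theorem for $H$.

Suppose first that $G/H$ is finite. A dense finitely generated $kG$-submodule of $M$ is finitely generated over $kH$, and it is dense over $kH$ by Lemma 4.2(4). So $M$ is finitely presented over $kH$, and hence over $kG$. The assertion about $\operatorname{pd}_kM$ also follows.

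Now let $G=H\rtimes\langle t\rangle$ with $t$ of infinite order. Choose a finitely generated $kH$-submodule $U\subseteq M$ such that $\sum_{i\in\mathbb Z}t^iU$ is dense. For integers $a\le b$, put
$$C_{a,b}=\operatorname{cl}_H\Big(\sum_{i=a}^bt^iU\Big)\subseteq M.$$
By Lemma 4.2(2) and induction, each $C_{a,b}$ is finitely presented over $kH$, and has finite projective dimension over $k$ if $k$ is regular. By Lemma 4.2(3) and (4),
$$tC_{a,b}=C_{a+1,b+1},\qquad\bigcup_{a\le b}C_{a,b}=M. \tag{4}$$

The role of leading coefficients is played by the $kH$-modules
$$L_m=C_{0,m}/C_{1,m}\qquad(m\ge1).$$
Each is admissible, being a submodule of $M/C_{1,m}$. The map $U\to L_m$ is dense, because $\sum_{i=0}^mt^iU$ is dense in $C_{0,m}$. Hence the natural maps $L_m\to L_{m+1}$ are dense.

By Lemma 5.2 there is $n\ge1$ such that $L_n\to L_m$ is bijective for all $m\ge n$. Put $B=C_{0,n}$ and $D=C_{1,n}$. Surjectivity and injectivity say, respectively, that
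$$C_{0,m}=B+C_{1,m},\qquad B\cap C_{1,m}=D\qquad(m\ge n). \tag{5}$$

Both $D$ and $t^{-1}D=C_{0,n-1}$ lie in $B$. We claim that the following sequence of $kG$-modules is exact:
$$0\to kG\otimes_{kH}D\xrightarrow{\ \delta\ }kG\otimes_{kH}B\xrightarrow{\ \mu\ }M\to0. \tag{6}$$
Here $\mu$ is multiplication, and $\delta(r\otimes y)=r\otimes y-rt\otimes t^{-1}y$. The map $\delta$ is well defined because $t$ normalises $H$, and clearly $\mu\delta=0$.

*The map $\delta$ is injective.* It preserves the term of lowest degree in a sum $\sum t^i\otimes y_i$.

*The map $\mu$ is surjective.* By (4), (5) and induction on $m$, we have $C_{0,m}=\sum_{i=0}^{m-n}t^iB$ for $m\geq n$. So $M=\sum_{i\in\mathbb Z}t^iB$ by (4).

*The sequence is exact in the middle.* Let $z\in\ker\mu$. After multiplying by a power of $t$, write $z=\sum_{i=0}^pt^i\otimes b_i$ with $b_i\in B$. We induct on $p$. If $p=0$, then $b_0=0$. Otherwise
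$$b_0=-\sum_{i=1}^pt^ib_i\in B\cap C_{1,n+p}=D.$$
So $z-\delta(1\otimes b_0)$ lies in $\ker\mu$ and involves only $t,\dots,t^p$. By induction it lies in the image of $\delta$.

Thus (6) is exact. Since $B$ and $D$ are finitely presented over $kH$, the module $M$ is finitely presented over $kG$. As $k$-modules, the first two terms of (6) are direct sums of copies of $D$ and $B$. So $\operatorname{pd}_kM<\infty$ if $k$ is regular. This proves Theorem 5.1. ∎

### 5.4. Proof of Theorem A

We use the following result of Jaikin-Zapirain and Linton.

**Theorem 5.3** ([JL, Theorem 1.3]). *Let a group act on a tree with coherent vertex stabilisers, and let $R$ be a nonzero commutative ring. Then every subgroup of type $\mathrm{FP}_2(R)$ is finitely presented.*

*Part (1).* The module $kG$ is admissible, so every left ideal is admissible. By Theorem 5.1, every finitely generated left ideal is finitely presented.

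*Part (2).* Let $K\le G$ be finitely generated. Then $K\in\mathcal P$, so $\mathbb ZK$ is coherent. The trivial module $\mathbb Z$ is finitely presented over $\mathbb ZK$, so $K$ is of type $\mathrm{FP}_\infty$.

Now induct along a chain $F=G_0\trianglelefteq\dots\trianglelefteq G_r=G$. Free groups are coherent, and coherence passes to finite extensions. If $G_{i+1}/G_i\cong\mathbb Z$, then $G_{i+1}$ acts on a line with vertex stabilisers $G_i$, and Theorem 5.3 shows that $G_{i+1}$ is coherent. Finally, a finitely presented group of type $\mathrm{FP}_\infty$ is of type $\mathrm F_\infty$.

*Part (3).* Let $k$ be regular, and let $M=(kG)^q/N$ be finitely presented. Theorem 5.1 applies to $N$, so $\operatorname{pd}_kM<\infty$. This holds for every $G\in\mathcal P$.

If $G$ is torsion-free, then $\operatorname{cd}G<\infty$. This follows by induction along the chain, using Serre's theorem [Br, VIII.3.1] at the finite steps. The spectral sequence $H^p(G;\operatorname{Ext}^q_k(M,-))\Rightarrow\operatorname{Ext}_{kG}^{p+q}(M,-)$ gives
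$$\operatorname{pd}_{kG}M\le\operatorname{cd}G+\operatorname{pd}_kM<\infty. \tag{7}$$
Since $M$ is also of type $\mathrm{FP}_\infty$, it has a finite resolution by finitely generated projective modules. ∎

## 6. Virtually special groups

*Proof of Theorem B.* The implication (1)⇒(2) is [FLS, Corollary 1.4]. The implication (2)⇒(3) is Theorem A, and (3)⇒(4) is trivial.

Assume (4). Let $K\le G$ be finitely generated, with augmentation ideal $I_K\subseteq kK$. The left ideal $kG\otimes_{kK}I_K$ of $kG$ is finitely generated, hence finitely presented. By faithful flatness $I_K$ is finitely presented. So every finitely generated subgroup of $G$ is of type $\mathrm{FP}_2(k)$.

A finite-index subgroup of $G$ embeds in a right-angled Artin group $A_\Gamma$ [HW], and we may take $\Gamma$ finite. It therefore suffices to show that every subgroup $H\le G$ that embeds in such an $A_\Gamma$ is coherent. We induct on the number of vertices of $\Gamma$, the empty graph being trivial.

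For a vertex $v$, the group $A_\Gamma$ is an HNN extension of $A_{\Gamma-v}$. So $H$ acts on a tree with vertex stabilisers that embed in $A_{\Gamma-v}$. These are coherent by induction, and $H$ is coherent by Theorem 5.3. ∎

**Remark.** Fisher [Fi, Conjecture 1.4] conjectured that three conditions are equivalent for a RFRS group $G$ of type FP:

- (a) $G$ is coherent;
- (b) $\mathbb QG$ is coherent;
- (c) the algebra $\mathcal U(G)$ of affiliated operators has weak dimension at most one over $\mathbb QG$.

For RFRS groups with a finite classifying space, (b)⇒(c) is proved in [FLS], and [Fi] shows that (c) is equivalent to $G\in\mathcal P$. For these groups Theorem A supplies (c)⇒(a) and (c)⇒(b). Theorem B gives the remaining implication (a)⇒(b) when $G$ is virtually special. We do not prove that implication for other RFRS groups.

## 7. Three-manifold groups

Fix a Noetherian ring $k$. Say that $G$ has *property* $(\mathrm C_k)$ if every finitely presented $kG$-module is of type $\mathrm{FP}_\infty$ and, in case $k$ is regular, has finite projective dimension over $k$. By §5.4, every group in $\mathcal P$ has $(\mathrm C_k)$.

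The next lemma is standard, and its last part is essentially due to Waldhausen [Wa] and Åberg [Åb]. We include a proof.

**Lemma 7.1.**

1. *Property $(\mathrm C_k)$ passes to subgroups and to overgroups of finite index.*
2. *A group has $(\mathrm C_k)$ if all its finitely generated subgroups do.*
3. *The fundamental group of a finite graph of groups has $(\mathrm C_k)$ if the vertex groups have it and the edge groups are virtually polycyclic.*

*Proof.* For $H\le G$, induction $kG\otimes_{kH}-$ is exact, and it preserves and reflects finite generation. As a $k$-module, $kG\otimes_{kH}M$ is a direct sum of copies of $M$. This proves the assertion about subgroups. It also proves part 2, because every finitely presented $kG$-module is induced from a finitely presented module over a finitely generated subgroup. For overgroups of finite index, restrict modules to the subgroup.

For part 3, put $R=kG$ and let $M$ be finitely presented. The Bass–Serre tree gives an exact sequence
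$$0\to\bigoplus_eR\otimes_{kG_e}M\to\bigoplus_vR\otimes_{kG_v}M\to M\to0.$$
Lift a finite presentation $R^p\to R^q\to M$ to a map into this resolution. Choose finitely generated $kG_e$-submodules $M_e\subseteq M$ such that the image of $R^p$ lies in
$$Q_1=\bigoplus_eR\otimes_{kG_e}M_e.$$
Each $kG_e$ is Noetherian by Hall's theorem, so $Q_1$ is of type $\mathrm{FP}_\infty$.

For each $v$, write $M$ as a filtered colimit of finitely presented $kG_v$-modules. Since $Q_1$ and $R^q$ are finitely presented, their maps to $\bigoplus_vR\otimes_{kG_v}M$ factor through
$$Q_0=\bigoplus_vR\otimes_{kG_v}M_v$$
for some finitely presented modules $M_v$. Going further in the colimits, we may assume that the two resulting maps $R^p\to Q_0$ agree.

The map $Q_1\to Q_0$ is injective, because its composite with the map to $\bigoplus_vR\otimes_{kG_v}M$ is injective. By construction, the identity of $M$ factors through $Q_0/Q_1$. Both $Q_0$ and $Q_1$ are of type $\mathrm{FP}_\infty$. If $k$ is regular, both have finite projective dimension over $k$, since the vertex and edge groups have $(\mathrm C_k)$. The same therefore holds for $Q_0/Q_1$ and for its summand $M$. ∎

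*Proof of Theorem C.* We first show that $G$ has $(\mathrm C_k)$. By Lemma 7.1 and Scott's compact core theorem [Sc], we may assume that $G=\pi_1N$ with $N$ compact and orientable. A manifold with boundary is a retract of its double, so we may also assume that $N$ is closed.

By prime decomposition and geometrisation (see [AFW]), $G$ is the fundamental group of a finite graph of groups with edge groups trivial or $\mathbb Z^2$. Each vertex group is the fundamental group of a compact Seifert manifold or of a finite-volume hyperbolic 3-manifold. By Lemma 7.1 it suffices to show that these groups lie in $\mathcal P$.

The fundamental group of an orientable surface is free or free-by-$\mathbb Z$, so it lies in $\mathcal P$. By the theorems of Agol and Wise [Ag1, Ag2, Wi], a finite-volume hyperbolic 3-manifold has a finite cover that fibres over the circle. Its group therefore lies in $\mathcal P$.

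A compact Seifert manifold is finitely covered by an orientable circle bundle over an orientable surface $\Sigma$. If $\Sigma$ is a sphere, the group of this bundle is cyclic. If $\Sigma$ has boundary, the bundle is trivial and its group is $F\times\mathbb Z$ with $F$ free. Otherwise the bundle becomes trivial over an infinite cyclic cover of $\Sigma$, so its group is $(F\times\mathbb Z)$-by-$\mathbb Z$. All these groups lie in $\mathcal P$.

So every 3-manifold group has $(\mathrm C_k)$, and its group ring over $k$ is coherent.

Finally, let $G$ be a torsion-free 3-manifold group and let $k$ be regular. A finitely presented $kG$-module is induced from a finitely presented $kH$-module $M$, for some finitely generated $H\le G$. By the core theorem, prime decomposition, the sphere theorem and Serre's theorem, $\operatorname{cd}H\le3$. By $(\mathrm C_k)$ and (7), $M$ has a finite resolution by finitely generated projective $kH$-modules. Inducing this resolution to $G$ completes the proof. ∎
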